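\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\PM}{PM}

\title{Counting Perfect Matchings Deterministically\\ in Time Exponential in the Stable Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A perfect matching of a graph is a set of edges which covers every vertex exactly once. We give a deterministic algorithm which approximates the number of perfect matchings of any $d$-regular bipartite graph with $n$ vertices on each side, within relative error $1/\poly(n)$, in time $\exp(\tilde O(n/d))$. No expansion or connectivity is assumed. The algorithm applies to the multilinear coefficient of every doubly stochastic stable polynomial, and its running time is $\exp(\tilde O(s))$, where $s$ is the stable rank of the polynomial. We also prove that this is optimal up to logarithmic factors in the exponent: every deterministic algorithm which accesses the polynomial by evaluations needs $2^{\Omega(s)}$ of them. In particular, stability and evaluation alone cannot yield an FPTAS for the permanent.
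\end{abstract}

\section{Introduction}

A perfect matching of a graph is a set of edges which covers every vertex exactly once. For a bipartite graph, the number of perfect matchings is the permanent of the biadjacency matrix, and computing it is \#P-complete. We study deterministic approximation: given $0<\eps<1$, we want to output a number within a factor $1\pm\eps$ of the count. An algorithm which does so in time $\poly(n,1/\eps)$ is a fully polynomial-time approximation scheme (FPTAS), and its randomized counterpart is an FPRAS. The permanent has an FPRAS~\cite{JSV04}. Our first result is a deterministic algorithm for every $d$-regular bipartite graph with $n$ vertices on each side and $d\ge2$, with running time
\[
 d^{\,O\left(\frac nd\log d+\log\frac1\eps\right)}\cdot\poly(n).
\]
This is quasi-polynomial when $d\ge n/(\log n)^{O(1)}$. For inverse polynomial $\eps$ and $d\ge n^a$, it is $\exp(\tilde O(n^{1-a}))$, where $\tilde O$ hides factors polynomial in $\log n$. To our knowledge, no deterministic scheme with running time $\exp(n^{1-\Omega(1)})$ was known for all regular bipartite graphs of a given polynomial degree.

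Our starting point is the FPTAS of Lin, Liu and Lu for counting edge covers in arbitrary graphs~\cite{LLL14}. They point to the permanent as a central case of the gap between FPRAS and FPTAS. They also ask about edge covers with a small weight $\lambda$ per edge, and as $\lambda\to0$ these concentrate on perfect matchings whenever one exists. The gap for the permanent is still large. Matrix scaling gives a factor $e^n$ in polynomial time~\cite{LSW00}, and this was only recently improved to $(1+\eps)^n$~\cite{DJ26} and to $\exp(O(n(\log\log n)^2/\log n))$~\cite{KLM26}. At constant relative error, the trade-off of~\cite{KLM26} takes exponential time. Small relative error was known for special matrices. Barvinok gave a quasi-polynomial algorithm when all entries lie in a fixed interval $[\theta,1]$~\cite{Bar17}. The closest work to ours is that of Yi~\cite{Yi26}, who gave an FPTAS when the minimum degree is at least $(1/2+\gamma)n$. That algorithm is faster than ours on its class, but it uses a spectral gap and entries of order $1/n$. We need neither. For the sum over all matchings, Yin and Zhang recently gave a quasi-polynomial algorithm at fixed activity~\cite{YZ26}; its exponent grows with the activity, so it does not reach perfect matchings.

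The permanent of a matrix $P$ is also the coefficient of $z_1\cdots z_n$ in the stable polynomial $\prod_i\sum_jP_{ij}z_j$. Gurvits showed that the factor $e^n$ can be achieved for this coefficient in every homogeneous stable polynomial with nonnegative coefficients, using only evaluations~\cite{Gur08}. Our algorithm works in the same model. We attach to a doubly stochastic stable polynomial a number $s\in[1,n]$, its \emph{stable rank}, which equals $\sum_{ij}P_{ij}^2$ for a permanent. The running time is $\exp(O(s\log^2 n+\log n\log\frac1\eps))$ (Theorem~\ref{thm:main}). This also covers mixed discriminants and $b$-factors.

Our second result is that this dependence on $s$ cannot be avoided in that model. Every deterministic algorithm needs $2^{\Omega(s)}$ evaluations to reach relative error $1/\poly(s)$, and with polynomially many evaluations it cannot beat the factor $\exp(\Omega(n/\log^6n))$ (Theorem~\ref{thm:lower}). So for inverse polynomial error and $s\ge n^{\Omega(1)}$, the deterministic query complexity is $\exp(\tilde\Theta(s))$. This is an analogue for stable polynomials of the lower bounds for volume~\cite{BF87} and for bases of matroids~\cite{ABF94}. We do not obtain an FPTAS for the general permanent. The lower bound shows that such an algorithm must use more about the permanent than stability and evaluation.

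The usual deterministic methods are correlation decay and Taylor expansion of $\log Z$ in a zero-free region. We use neither. We project the variables onto a subspace of dimension $O(s)$, where the coefficient can be computed exactly as in Barvinok's algorithm for matrices of low rank~\cite{Bar96}. Then we expand the coefficient itself in the remaining directions. The main work is to show that the interpolating polynomial is at most $e^{-n+\tilde O(s)}$ on a disk of radius two. The factor $e^{-n}$ is exactly the one in the van der Waerden bound, so an additive error becomes a relative one. The proof writes the low rank part as a Gaussian integral. This device is classical, and Gaussian integrals are also central in~\cite{Yi26}. The lower bound rests on a quantitative Newton inequality, which shows that an elementary symmetric polynomial stays stable under a random perturbation of all its coefficients.

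\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $\one$ for the all-one vector. For $T\subseteq[n]$, let $z^T=\prod_{j\in T}z_j$ and $\partial_T=\prod_{j\in T}\partial/\partial z_j$. Norms of vectors are Euclidean, and $e_k$ is the elementary symmetric polynomial of degree $k$. A standard complex Gaussian vector in $\C^r$ has density $\pi^{-r}e^{-\norm{w}^2}$.

\begin{definition}
A polynomial is {\bf stable} if it is nonzero whenever all its variables have positive imaginary part. A stable polynomial $p(z_1,\dots,z_n)$ is {\bf doubly stochastic} if it is homogeneous of degree $n$, has nonnegative coefficients, and satisfies $p(\one)=1$ and $\nabla p(\one)=\one$. For such $p$, let
\[
 H\triangleq-\nabla^2\log p(\one),\qquad s\triangleq\tr H .
\]
We call $s$ the {\bf stable rank} of $p$. For any polynomial $p$, we write $Z(p)$ for its coefficient of $z_1\cdots z_n$.
\end{definition}

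For example, let $P$ be a doubly stochastic matrix and $p(z)=\prod_i(Pz)_i$. Then $Z(p)=\per(P)$, $H=P^{\mathsf T}P$ and $s=\sum_{ij}P_{ij}^2$, which is the usual stable rank of $P$. Matrix scaling is the standard way to bring a nonnegative matrix to this normal form~\cite{LSW00}.

A real homogeneous polynomial $g$ is \emph{hyperbolic} in a direction $v$ if $g(v)\ne0$ and $t\mapsto g(y+tv)$ has only real roots for every real $y$. It is stable if and only if it is hyperbolic in every direction with positive coordinates. We use three known theorems.
\begin{itemize}
\item[(F1)] (G{\aa}rding~\cite{Gar59}) If $g$ is hyperbolic in the direction $v$, then it is hyperbolic in every direction in the connected component of $\{g\neq0\}$ which contains $v$.
\item[(F2)] (Helton and Vinnikov~\cite{HV07}, see~\cite{LPR05}) If $q(a,b,c)$ has degree $n$, is hyperbolic in the direction $(1,0,0)$, and $q(1,0,0)=1$, then $q=\det(aI+bX+cY)$ for some real symmetric $n\times n$ matrices $X,Y$.
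\item[(F3)] (Gurvits~\cite{Gur08}) Every doubly stochastic stable polynomial satisfies $Z(p)\ge n!/n^n\ge e^{-n}$.
\end{itemize}

The next proposition is a form of Sz\'asz's inequality; see~\cite{Kne19} for related bounds.

\begin{proposition}\label{prop:growth}
Let $p$ be a doubly stochastic stable polynomial. Then $0\preceq H\preceq I$ and $H\one=\one$, so that $1\le s\le n$. Moreover, for every $z\in\C^n$,
\[
 \abs{p(z)}\le\exp\left(\frac{z^*Hz-n}{2}\right).
\]
\end{proposition}
\begin{proof}
Let $z=x+iy$ with $x,y$ real. By (F2), $p(a\one+bx+cy)=\det(aI+bX+cY)$. Differentiating $\log p(\one+bx)$ twice at $b=0$ gives $x^{\mathsf T}Hx=\tr X^2$. Likewise $y^{\mathsf T}Hy=\tr Y^2$. Hence $H\succeq0$, and the squared singular values of $X+iY$ sum to $z^*Hz$. Applying $t\le e^{t-1}$ to each of them gives
\[
 \abs{p(z)}^2=\abs{\det(X+iY)}^2\le\exp(z^*Hz-n).
\]
The coefficients of $p$ form a probability distribution on exponent vectors, and its covariance matrix is $I-H$. So $H\preceq I$. All exponent vectors have the same sum, so $(I-H)\one=0$.
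\end{proof}

Our algorithm accesses $p$ by exact evaluations at rational points. We assume that $p$ has rational coefficients, and running times omit a factor polynomial in the length of the answers. For permanents and mixed discriminants, an evaluation takes polynomial time.

\section{The Low Rank Expansion}\label{sec:expansion}

In this section we express $Z(p)$ through instances of low rank. Let $V$ be a real $n\times r$ matrix with orthonormal columns, where $r\ge1$, and let $\Pi=VV^{\mathsf T}$ and $\Pi^\perp=I-\Pi$. Define
\[
 c(\theta)\triangleq Z\big(p(\Pi z+\theta\,\Pi^\perp z)\big)=\sum_{j=0}^nc_j\theta^j .
\]
Thus $c(1)=Z(p)$. For $T\subseteq[n]$, let $a_T$ be the coefficient of $z^{[n]\setminus T}$ in $(\partial_Tp)(\Pi z)$.

\begin{lemma}\label{lem:expansion}
For $0\le k<n$,
\begin{equation}\label{eq:estimate}
 \sum_{j=0}^kc_j=\sum_{\abs T\le k}(-1)^{k-\abs T}\binom{n-\abs T-1}{k-\abs T}\,a_T .
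\end{equation}
\end{lemma}
\begin{proof}
We have $\Pi z+\theta\Pi^\perp z=(1-\theta)\Pi z+\theta z$. Take the Taylor expansion of $p$ around $(1-\theta)\Pi z$. Terms divisible by some $z_j^2$ do not contribute to the coefficient of $z_1\cdots z_n$, and $\partial_Tp$ is homogeneous of degree $n-\abs T$. Hence
\[
 c(\theta)=\sum_{T\subseteq[n]}\theta^{\abs T}(1-\theta)^{n-\abs T}a_T .
\]
Now add up the coefficients of degree at most $k$, using $\sum_{i=0}^{b}(-1)^i\binom ai=(-1)^b\binom{a-1}{b}$.
\end{proof}

\begin{lemma}\label{lem:term}
For $\abs T<n$, the number $a_T$ can be computed with $2^{\abs T}\poly\big(\binom{n+r}{r}\big)$ evaluations of $p$ and arithmetic operations.
\end{lemma}
\begin{proof}
For any point $x$, the value $\partial_Tp(x)$ is the coefficient of $t^{\abs T}$ in
\begin{equation}\label{eq:difference}
 \sum_{S\subseteq T}(-1)^{\abs{T\setminus S}}\,p(x+t\one_S).
\end{equation}
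So it can be found from $2^{\abs T}(n+1)$ evaluations.

The polynomial $(\partial_Tp)(Vw)=\sum_\alpha q_\alpha w^\alpha$ is a form of degree $n-\abs T$ in $r$ variables. It is determined by its values at the nonnegative integer points with coordinate sum $n-\abs T$. There are at most $\binom{n+r}{r}$ such points, and we find all $q_\alpha$ by interpolation.

It remains to substitute $w=V^{\mathsf T}z$. The coefficient of $z^{[n]\setminus T}$ in $(V^{\mathsf T}z)^\alpha$ equals $\alpha!$ times the coefficient of $w^\alpha$ in $\prod_{j\notin T}(Vw)_j$. Indeed, both are the permanent of the matrix obtained from the rows of $V$ outside $T$ by repeating the $l$-th column $\alpha_l$ times. We expand this product one factor at a time, and it never has more than $\binom{n+r}{r}$ monomials.
\end{proof}

We remark that (\ref{eq:difference}) with $T=[n]$ and $x=0$ computes $Z(p)$ exactly with $2^n\poly(n)$ operations.

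\section{Estimating the Coefficient}\label{sec:algorithm}

The full expansion has $2^n$ terms, so we truncate it. Fix $\tau\triangleq1/1600$. We let the columns of $V$ span the eigenvectors of $H$ whose eigenvalues exceed a threshold $\tau'\in[\tau/2,\tau]$. Since $H\one=\one$ and $\tr H=s$, we have $1\le r\le\min\{n,3200s\}$. Put
\[
 B\triangleq e^{1600s}\left(\frac{11n}{r}\right)^r .
\]

\begin{algorithm}[h]
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\Input{A doubly stochastic stable polynomial $p$; accuracy $\eps$}
\Output{An estimate of $Z(p)$}
Compute $H$ by interpolation, and then $s$, $\tau'$, $V$ and $r$\;
Choose an integer $k$ with $\log_2(4B/\eps)\le k\le\log_2(4B/\eps)+2$\;
\eIf{$k\ge n$}{\Return{$Z(p)$, computed exactly by (\ref{eq:difference})}\;}
{Compute $a_T$ for all $\abs T\le k$ by Lemma~\ref{lem:term}\;
\Return{the right hand side of (\ref{eq:estimate})}\;}
\caption{Estimate $Z(p)$}\label{alg}
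\end{algorithm}

Let $\ell\triangleq\ln(2n/s)$. The function $x\mapsto x\ln(11n/x)$ is increasing on $(0,n]$, so $r\ln(11n/r)=O(s\ell)$. Therefore
\[
 s\le k=O\big(s\ell+\ln(1/\eps)\big),\qquad \binom{n+r}{r}\le\left(\frac{2en}{r}\right)^r=e^{O(s\ell)} .
\]
If $k<n$, there are at most $(en/k)^k=e^{O(k\ell)}$ sets $T$. If $k\ge n$, then $2^n\le2^k$. In both cases the number of operations is
\begin{equation}\label{eq:time}
 \exp\big(O(s\ell^2+\ell\ln(1/\eps))\big)\cdot\poly(n).
\end{equation}

The matrix $V$ need not be rational, so we round it. We choose $\tau'$ at distance $\Omega(1/n)$ from the spectrum of $H$. Then a suitable $V$ can be approximated to $b$ bits in time polynomial in $b$ and the length of $H$. Lemma~\ref{lem:term} does not use orthonormality, so it applies to the rounded matrix. Each $a_T$ is a polynomial of degree at most $n$ in the entries of $\Pi$. Its coefficients are nonnegative and have sum at most $n^{n-\abs T}\partial_Tp(\one)\le n^n$. Hence rounding changes (\ref{eq:estimate}) by at most $n^{O(n)}2^{-b}$, which is below $\eps e^{-n}/2$ for some $b=O(n\log n+\log(1/\eps))$. Everything else is exact rational arithmetic, consisting of sums, products of linear forms and solutions of linear systems. So (\ref{eq:time}) also bounds the bit complexity.

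\section{Exponential Decay Property}\label{sec:decay}

We now show that the truncation error decays exponentially, starting from the correct scale $e^{-n}$. In this section $V$ is the exact matrix chosen in Section~\ref{sec:algorithm}.

\begin{theorem}\label{thm:decay}
For all complex $\theta$ with $\abs\theta\le2$, we have $\abs{c(\theta)}\le e^{-n}B$. Consequently, for every $k\ge0$,
\[
 \Big|Z(p)-\sum_{j=0}^kc_j\Big|\le e^{-n}B\,2^{-k}.
\]
\end{theorem}

Before the proof we give two lemmas. The first one replaces a derivative by an average over a bounded random variable. The variable is chosen so that its mean is close to $\bar u$ when $\abs u$ is close to one.

\begin{lemma}\label{lem:average}
For every $u\in\C$ there is a pair $(\zeta,\omega)$ of bounded complex random variables such that
\[
 u\,\varphi(0)+\varphi'(0)=\E[\omega\,\varphi(\zeta)]
\]
for every univariate polynomial $\varphi$, and
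\[
 \abs\omega\le e^{\abs u-1},\qquad \abs{\zeta-\E\zeta}\le10,\qquad \abs{\E\zeta-\bar u}\le3\big|\abs u-1\big| .
\]
\end{lemma}
\begin{proof}
{\bf Case 1}, $\abs u\ge1/2$. Let $\omega=u$ and $\zeta=2e^{i\phi}/u$, where $\phi$ has density $(1+\cos\phi)/(2\pi)$ on $[0,2\pi)$. Then $\E\zeta=1/u$ and $\E\zeta^j=0$ for $j\ge2$, which gives the identity. We have $\abs u\le e^{\abs u-1}$ and $\abs{\zeta-\E\zeta}\le6$. Also
\[
 \abs{\frac1u-\bar u}=\Big(1+\frac1{\abs u}\Big)\big|\abs u-1\big|\le3\big|\abs u-1\big| .
\]

{\bf Case 2}, $\abs u<1/2$. Let $\zeta$ be uniform on the circle of radius $10$, and let $\omega=u+1/\zeta$. Then $\E[\omega\zeta^j]$ is $u$ for $j=0$, is $1$ for $j=1$, and is $0$ for $j\ge2$. The function $e^{x-1}-x$ is decreasing on $[0,1]$ and exceeds $1/10$ at $x=1/2$. So $\abs\omega\le\abs u+1/10\le e^{\abs u-1}$. Finally $\E\zeta=0$ and $\abs u\le1-\abs u$.
\end{proof}

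The second lemma is a standard bound for quadratic forms.

\begin{lemma}\label{lem:quadratic}
Let $\eta_1,\dots,\eta_n$ be independent complex random variables with mean zero and $\abs{\eta_j}\le10$. If $0\preceq M\preceq I/400$, then $\E\exp(\eta^*M\eta)\le\exp(400\tr M)$.
\end{lemma}
\begin{proof}
Let $g$ be a standard complex Gaussian vector and $h=M^{1/2}g$. Then $\exp(\eta^*M\eta)=\E_g\exp(2\,\mathrm{Re}\,h^*\eta)$. By Hoeffding's lemma, $\E_\eta\exp(2\,\mathrm{Re}\,h^*\eta)\le\exp(200\norm h^2)$. Therefore
\[
 \E\exp(\eta^*M\eta)\le\E_g\exp(200\,g^*Mg)=\det(I-200M)^{-1}\le\exp(400\tr M),
\]
where we used $(1-x)^{-1}\le e^{2x}$ for $0\le x\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $w$ be a standard complex Gaussian vector in $\C^r$. For every polynomial $F$ and every $a\in\C^r$, we have $F(a)=\E_w[F(w)e^{w^*a}]$, as one checks on monomials. Apply this with $a=V^{\mathsf T}z$, and write $u=\overline{Vw}$. We get
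\[
 p(\Pi z+\theta\Pi^\perp z)=\E_w\Big[e^{\sum_ju_jz_j}\,p(Vw+\theta\Pi^\perp z)\Big].
\]
The Gaussian density allows us to differentiate under the expectation. Taking the coefficient of $z_1\cdots z_n$ gives $c(\theta)=\E_wL(w)$, where
\[
 L(w)\triangleq\prod_{j=1}^n\Big(u_j+\frac{\partial}{\partial z_j}\Big)\,p(Vw+\theta\Pi^\perp z)\,\Big|_{z=0}.
\]

Fix $w$. Let $(\zeta_j,\omega_j)$ be independent pairs given by Lemma~\ref{lem:average} for $u_j$. Then
\begin{equation}\label{eq:L}
 L(w)=\E\Big[\prod_j\omega_j\cdot p(Vw+\theta\Pi^\perp\zeta)\Big].
\end{equation}
Put $\Delta\triangleq\sum_j(\abs{u_j}-1)^2$. We bound the two factors in (\ref{eq:L}) separately.

For the first factor, we use $x-1=\frac12(x^2-1)-\frac12(x-1)^2$ and $\norm u=\norm w$. This gives
\begin{equation}\label{eq:first}
 \prod_j\abs{\omega_j}\le\exp\left(\frac{\norm w^2-n}{2}-\frac\Delta2\right).
\end{equation}

For the second factor, let $H_\perp=H\Pi^\perp$. Since $\Pi$ is a spectral projection of $H$, we have $0\preceq H_\perp\preceq\tau I$ and $\tr H_\perp\le s$. The vector $\bar u=Vw$ lies in the range of $\Pi$, so $H_\perp\bar u=0$. Write
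\[
 \zeta-\bar u=\eta+\delta,\qquad \eta=\zeta-\E\zeta,\qquad \delta=\E\zeta-\bar u .
\]
Lemma~\ref{lem:average} gives $\norm\delta^2\le9\Delta$. For $x=Vw+\theta\Pi^\perp\zeta$, the cross terms in $x^*Hx$ vanish, and so
\begin{align*}
 x^*Hx&=(Vw)^*H(Vw)+\abs\theta^2(\eta+\delta)^*H_\perp(\eta+\delta)\\
 &\le\norm w^2+8\,\eta^*H_\perp\eta+72\tau\Delta .
\end{align*}
By Proposition~\ref{prop:growth},
\begin{equation}\label{eq:second}
 \abs{p(x)}\le\exp\left(\frac{\norm w^2-n}{2}+4\,\eta^*H_\perp\eta+36\tau\Delta\right).
\end{equation}

Now multiply (\ref{eq:first}) and (\ref{eq:second}), and apply Lemma~\ref{lem:quadratic} with $M=4H_\perp$. As $36\tau\le1/4$, we obtain
\[
 \abs{L(w)}\le\exp\left(-n+1600s+\norm w^2-\frac\Delta4\right).
\]
The term $\norm w^2$ cancels the Gaussian density exactly, and $\Delta$ makes the integral converge. Indeed, let $\kappa=r/(2n)\le1/2$. By the triangle inequality and by completing the square,
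\[
 \Delta\ge(\norm w-\sqrt n)^2\ge\kappa\norm w^2-\frac{\kappa n}{1-\kappa}\ge\kappa\norm w^2-r .
\]
Therefore
\[
 \abs{c(\theta)}\le e^{-n+1600s}\,e^{r/4}\,\pi^{-r}\int_{\C^r}e^{-\kappa\norm w^2/4}\,dw
 =e^{-n+1600s}\left(\frac{8e^{1/4}n}{r}\right)^r\le e^{-n}B .
\]
Finally, Cauchy's estimate gives $\abs{c_j}\le e^{-n}B2^{-j}$. Summing over $j>k$ proves the second claim.
\end{proof}

\section{Counting Perfect Matchings}

We can now put the pieces together.

\begin{theorem}\label{thm:main}
Let $p$ be a doubly stochastic stable polynomial in $n$ variables with stable rank $s$, and let $0<\eps<1$. Algorithm~\ref{alg} is deterministic and outputs $\hat Z$ with $(1-\eps)Z(p)\le\hat Z\le(1+\eps)Z(p)$ in time
\[
 \left(\frac{2n}{s}\right)^{O\left(s\log\frac{2n}{s}+\log\frac1\eps\right)}\cdot\poly(n).
\]
\end{theorem}
\begin{proof}
The running time is (\ref{eq:time}). If $k\ge n$, the output is exact. Otherwise, Lemma~\ref{lem:expansion} and Theorem~\ref{thm:decay} bound the truncation error by $\eps e^{-n}/4$, and the rounding error is at most $\eps e^{-n}/2$. By (F3), their sum is at most $\eps Z(p)$.
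\end{proof}

A $b$-factor of a graph is a set of edges which covers every vertex exactly $b$ times. A perfect matching is a $1$-factor.

\begin{corollary}\label{cor:regular}
Let $G$ be a $d$-regular bipartite graph with $n$ vertices on each side, where $d\ge2$, and let $1\le b\le d$. The number of $b$-factors of $G$ can be approximated deterministically within a factor $1\pm\eps$ in time
\[
 d^{\,O\left(\frac{nb}{d}\log d+\log\frac1\eps\right)}\cdot\poly(n).
\]
\end{corollary}
\begin{proof}
Give each right vertex $j$ the variables $z_{j,1},\dots,z_{j,b}$, and let $x_j$ be their average. Let $N(i)$ be the neighborhood of a left vertex $i$, and define
\[
 p(z)=\prod_i\frac{e_b\big((x_j)_{j\in N(i)}\big)}{\binom db}.
\]
Elementary symmetric polynomials are stable, so $p$ is stable. It has degree $nb$ in $nb$ variables. The variable $z_{j,l}$ occurs in $d$ factors. Each of them is affine in $z_{j,l}$ and has logarithmic derivative $1/d$ at $\one$. Hence $p$ is doubly stochastic, every diagonal entry of $H$ is $d\cdot d^{-2}$, and $s=nb/d$. Finally, $Z(p)$ is the number of $b$-factors times $\big(b!\,b^{-b}/\binom db\big)^n$.
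\end{proof}

Regularity is used only to bound $s$. The next corollary says that whenever the van der Waerden estimate is within a factor $\Gamma$ of the truth, it can be refined deterministically at a cost controlled by $\Gamma$.

\begin{corollary}
If $P$ is a doubly stochastic matrix with $\per(P)\le\Gamma e^{-n}$, then $\per(P)$ can be approximated deterministically within a factor $1\pm\eps$ in time $\Gamma^{O(\log^2n)}n^{O(1+\log(1/\eps))}$.
\end{corollary}
\begin{proof}
We use the inequality $\per(P)\ge\prod_{ij}(1-P_{ij})^{1-P_{ij}}$~\cite{GS14}. Since $(1-x)\ln(1-x)\ge-x+x^2/2$ on $[0,1]$, it gives $\per(P)\ge e^{-n+s/2}$. So $s\le2\ln\Gamma$.
\end{proof}

Theorem~\ref{thm:main} also applies to mixed discriminants. Let $A_1,\dots,A_n$ be positive semidefinite with $\tr A_i=1$ and $\sum_iA_i=I$, and let $p(z)=\det(\sum_iz_iA_i)$. Then $Z(p)$ is their mixed discriminant and $s=\sum_i\tr A_i^2$. The running time is quasi-polynomial whenever all eigenvalues of all $A_i$ are at most $(\log n)^{O(1)}/n$.

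The exponent $n/d$ is natural, because a $d$-regular graph can simulate an arbitrary cubic graph with about $n/d$ vertices. The construction is in the spirit of Dagum and Luby~\cite{DL92}. We write $\PM(G)$ for the number of perfect matchings of $G$.

\begin{proposition}\label{prop:gadget}
Let $G_0$ be a cubic bipartite graph with $N$ vertices on each side, and let $d=3b$. In polynomial time one can construct a $d$-regular bipartite graph $G$ with $N(3d+1)$ vertices on each side, and a positive integer $C$, such that $\PM(G)=C\cdot\PM(G_0)$.
\end{proposition}
\begin{proof}
Replace each edge $(u,v)$ by a copy of $K_{d,d}$ from which a matching of size $b$ has been removed. Join $u$ to the $b$ right endpoints of the removed matching, and join $v$ to its $b$ left endpoints. The result is $d$-regular. The two sides of a copy have equal size, so in a perfect matching $u$ is matched into the copy if and only if $v$ is. Let $\alpha$ be the number of ways to match a copy together with $u$ and $v$, and $\beta$ the number of ways to match it alone. Both are computed by inclusion and exclusion over the removed matching. Then $\PM(G)=\alpha^N\beta^{2N}\PM(G_0)$. The factor is positive because a regular bipartite graph has a perfect matching.
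\end{proof}

Hence a running time of $\exp((n/d)^{1-\Omega(1)})$ in Corollary~\ref{cor:regular}, even only for $d=\Theta(n^a)$ with one fixed $0<a<1$, would give running time $\exp(N^{1-\Omega(1)})$ for all cubic bipartite graphs.

\section{A Matching Lower Bound}

In this section we prove that the exponential dependence on $s$ is necessary. The algorithm may now evaluate $p$ at arbitrary complex points, chosen adaptively, and we count only the evaluations.

\begin{theorem}\label{thm:lower}
Let $m$ be a sufficiently large even integer, let $q\ge1$, and let $n\ge mq$. Consider a deterministic algorithm which makes at most $2^m/(10(m+1))$ evaluations. There are doubly stochastic stable polynomials $p_0,p_1$ in $n$ variables, both of stable rank at most $mq+1$, on which the algorithm receives the same answers, although
\[
 Z(p_1)\ge(1+m^{-5})^q\,Z(p_0).
\]
\end{theorem}

With $q=1$, relative error $m^{-5}/3$ requires $2^{\Omega(m)}$ evaluations at stable rank at most $m+1$. With $q=\Theta(m^5)$, any constant factor requires $2^{\Omega(n^{1/6})}$ evaluations. With $m=\Theta(\log n)$ and $q=\lfloor n/m\rfloor$, polynomially many evaluations cannot beat a factor $\exp(\Omega(n/\log^6n))$.

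Throughout the proof, $k=m/2$ and $D=\binom mk$. For $y\in\R^m$, we write $y^2=(y_1^2,\dots,y_m^2)$. We identify a vector $Q\in\R^D$ with the polynomial $\sum_{\abs S=k}Q_Sy^S$. The first lemma bounds the slack in Newton's inequality from below. The expansion with Catalan numbers which it starts from is known; see~\cite{Bra11}.

\begin{lemma}\label{lem:newton}
For $m\ge4$ and every $y\in\R^m$,
\[
 e_k(y)^2-e_{k-1}(y)\,e_{k+1}(y)\ge\frac{e_k(y^2)}{m^2}.
\]
\end{lemma}
\begin{proof}
Consider a monomial with $k-i$ squared variables and $2i$ other variables. Its coefficient on the left is $\binom{2i}{i}-\binom{2i}{i-1}=\binom{2i}{i}/(i+1)$. It equals $y^Sy^T$ for exactly $\binom{2i}{i}$ ordered pairs of $k$-sets, and each of these pairs has $\abs{S\triangle T}=2i$. Since $1/(i+1)=\int_0^12\rho^{2i+1}d\rho$, the left side is
\[
 \int_0^12\rho\sum_{\abs S=\abs T=k}\rho^{\abs{S\triangle T}}y^Sy^T\,d\rho .
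\]
The matrix $(\rho^{\abs{S\triangle T}})$, indexed by all subsets of $[m]$, is the $m$-th tensor power of $\left(\begin{smallmatrix}1&\rho\\\rho&1\end{smallmatrix}\right)$. Its eigenvalues are at least $(1-\rho)^m$. So the inner sum is at least $(1-\rho)^me_k(y^2)$. It remains to note that
\[
 \int_0^12\rho(1-\rho)^m\,d\rho=\frac{2}{(m+1)(m+2)}\ge\frac1{m^2}.\qedhere
\]
\end{proof}

Call $Q\in\R^D$ \emph{flat} if $\abs{Q(y)}\le\sqrt{e_k(y^2)}/(2m)$ for all $y\in\R^m$.

\begin{lemma}\label{lem:stable}
If $Q$ is flat, then $g=e_k+Q$ is stable, and its $D$ coefficients lie in $[1/2,3/2]$.
\end{lemma}
\begin{proof}
Taking $y=\one_S$ gives $\abs{Q_S}\le1/(2m)$, which proves the second claim.

Let $y\in\R^m$ have distinct coordinates, and let $f(t)=e_k(y+t\one)$. Up to a positive constant, $f$ is the $(m-k)$-th derivative of $\prod_j(t+y_j)$. So it has $k$ simple real roots. Its values at $-\infty$, at its $k-1$ critical points and at $+\infty$ are therefore nonzero and alternate in sign.

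We have $f'(t)=(m-k+1)\,e_{k-1}(y+t\one)$. At a critical point $t$, Lemma~\ref{lem:newton} and flatness thus give $\abs{Q(y+t\one)}\le\abs{f(t)}/2$. So $g(y+t\one)$ has the sign of $f(t)$ at every critical point. The same holds at $\pm\infty$, because its leading coefficient is $g(\one)>0$. Hence it has $k$ real roots.

By continuity of roots, this holds for every real $y$. So $g$ is hyperbolic in the direction $\one$. It is positive on the open positive orthant, and (F1) shows that it is stable.
\end{proof}

\begin{lemma}\label{lem:subspace}
For large $m$, every subspace $W\subseteq\R^D$ of dimension at least $D/2$ contains a flat vector $Q$ with $\sum_SQ_S^2\ge D/m^5$.
\end{lemma}
\begin{proof}
Let $G$ be a standard real Gaussian vector in $W$. For $v_j=(v_{j,0},v_{j,1})\in\R^2$, consider the multilinear form
\[
 G[v_1,\dots,v_m]=\sum_SG_S\prod_{j\in S}v_{j,1}\prod_{j\notin S}v_{j,0},
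\]
and let $M$ be its largest absolute value on unit vectors. At fixed unit vectors, it is a centered Gaussian of variance at most one. Take $7m$ equally spaced points on the unit circle, so that every unit vector is within $1/(2m)$ of one of them. Replacing the arguments one at a time shows that $M$ is at most twice the maximum over the $(7m)^m$ tuples of these points. By the union bound, $M\le4\sqrt{m\ln m}$ with probability at least $1-2(7/m)^m$. By Chebyshev's inequality, $\sum_SG_S^2\ge D/4$ with probability at least $1-16/D$. Fix $G$ with both properties.

Let $y\in\R^m$ have no zero coordinate, and let $b_j=e_j(y^2)$. This sequence is positive and log-concave. So for $t^2=b_{k-1}/b_k$, the largest of the numbers $b_jt^{2j}$ is attained at $j=k$. Taking $v_j=(1,ty_j)$, we get
\[
 t^{2k}G(y)^2\le M^2\prod_j(1+t^2y_j^2)=M^2\sum_{j=0}^mb_jt^{2j}\le M^2(m+1)\,b_kt^{2k}.
\]
Thus $\abs{G(y)}\le4\sqrt{m(m+1)\ln m}\,\sqrt{e_k(y^2)}$, and by continuity this holds for every real $y$. Hence $Q=G/\big(8m\sqrt{m(m+1)\ln m}\big)$ is flat, and
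\[
 \sum_SQ_S^2\ge\frac{D}{256\,m^3(m+1)\ln m}\ge\frac{D}{m^5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $Q\in\R^D$, let $Q^c(z)=\sum_SQ_Sz^{[m]\setminus S}$. Suppose that $Q$ is flat and $Q(\one)=0$. Put $g=e_k+Q$ and
\[
 p_Q\triangleq\frac{g\cdot g^c}{D^2}=\frac{(e_k+Q)(e_k+Q^c)}{D^2}.
\]
By Lemma~\ref{lem:stable}, $g$ is stable. Up to sign, $g^c(z)=z^{[m]}g(-1/z_1,\dots,-1/z_m)$, so $g^c$ is stable too. We have $p_Q(\one)=1$ and
\[
 \frac{\partial p_Q}{\partial z_j}(\one)=\frac1D\Big(\sum_{S\ni j}g_S+\sum_{S\not\ni j}g_S\Big)=1 .
\]
So $p_Q$ is a doubly stochastic stable polynomial in $m$ variables. Since $\sum_SQ_S=0$,
\begin{equation}\label{eq:gap}
 Z(p_Q)=\frac{1}{D^2}\sum_Sg_S^2=\frac1D\Big(1+\frac1D\sum_SQ_S^2\Big).
\end{equation}

Split the $n$ variables into $q$ blocks $z^{(1)},\dots,z^{(q)}$ of size $m$ and $n'=n-mq$ others. Let $h$ be the $n'$-th power of the average of the other variables, with $h=1$ if $n'=0$. Let
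\[
 p_0=h\prod_{a=1}^q\frac{e_k(z^{(a)})^2}{D^2},
\]
and run the algorithm on $p_0$. As $D\ge2^m/(m+1)$, it makes at most $D/10$ queries.

For each block $a$, let $W_a$ consist of all $Q\in\R^D$ such that $Q(\one)=0$ and $Q(z^{(a)})=Q^c(z^{(a)})=0$ for every queried point $z$. These are at most $1+4D/10\le D/2$ real linear conditions. Choose $Q_a\in W_a$ by Lemma~\ref{lem:subspace}, and let $p_1=h\prod_ap_{Q_a}(z^{(a)})$.

The polynomials $p_0$ and $p_1$ agree at all queried points, so the algorithm behaves identically on them. For products of doubly stochastic polynomials in disjoint sets of variables, $Z$ is multiplicative and the stable rank is additive. Each block has stable rank at most $m$, and $h$ contributes at most one. By (\ref{eq:gap}), $Z(p_1)\ge(1+m^{-5})^qZ(p_0)$.
\end{proof}

We remark that these instances are hard only for lack of randomness. The proof still works if the algorithm may also read coefficients of the factors $g$, since each such query adds one linear condition. With this access, a randomized algorithm estimates $\sum_Sg_S^2$ within a factor $1\pm\eps$ from $O(\eps^{-2})$ uniformly random coefficients, because they all lie in $[1/2,3/2]$.

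\section{Open Problems}

We have shown that the stable rank governs the deterministic cost of approximating the multilinear coefficient of a stable polynomial. The polynomials in our lower bound have exponentially many free parameters and are not products of linear forms. So the following questions remain open.
\begin{itemize}
\item Can the number of perfect matchings of every cubic bipartite graph be approximated deterministically in time $\exp(n^{1-\Omega(1)})$? By Proposition~\ref{prop:gadget}, this is necessary for any polynomial improvement of our exponent at polynomial degrees.
\item Is there a similar algorithm for regular graphs which are not bipartite? There (F3) has no direct analogue, since such a graph may have no perfect matching at all.
\item Is there an FPTAS for counting all matchings in an arbitrary graph? The algorithm of~\cite{YZ26} is quasi-polynomial.
\end{itemize}

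\end{document}
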